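\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}

\begin{document}
\title{Uniform convergence to equilibrium for arbitrary data:\\ Boltzmann--Poisson models with trap-assisted recombination\\ and the Vlasov--Poisson--Fokker--Planck system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential convergence to equilibrium, without any smallness condition, for two kinetic models of charge transport in a self-consistent Coulomb field. The first is the semiconductor Boltzmann--Poisson system with Pauli exclusion and trap-assisted recombination. The second is the three-dimensional periodic Vlasov--Poisson system with Fokker--Planck or relaxation collisions. In both cases the rate is independent of the initial data and of the Knudsen number. In the first case it is also independent of the lifetime of the trapped states.

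The key result is an entropy-entropy production inequality for time averages. For the second model, its proof excludes concentration of entropy and of field energy by combining optimal transport with a three-body virial estimate.
\end{abstract}

\section{Introduction and main results}

Our starting point is the kinetic system
\begin{equation}\label{trap}
\begin{cases}
\partial_t f_b+\alpha^{-1}\big(v_b\cdot\nabla_xf_b+\nabla\psi\cdot\nabla_kf_b\big)=\alpha^{-2}Q_b(f_b)+R_b,\qquad b=1,2,\\[2pt]
\varepsilon\,\partial_tn_{tr}=-\int_B(R_1+R_2)\,dk,\\[2pt]
\lambda^2\Delta\psi=\int_B(f_1+f_2)\,dk+\varepsilon n_{tr}-C,
\end{cases}
\end{equation}
with
\[
R_b=\gamma_b(k)\big(e^{-\omega_b(k)}n_{tr}(1-f_b)-f_b(1-n_{tr})\big),\qquad v_b=\nabla_k\omega_b .
\]
Here $f_1,f_2,n_{tr}\in[0,1]$ are the occupation numbers of the conduction band, the valence band and a trap level of a semiconductor. The wave vector $k$ ranges over the Brillouin zone $B$, and $\omega_b$ are the band energies. The operator $Q_b$ describes scattering within a band, and $R_b$ describes capture and emission by the traps. The function $C$ is the fixed background charge and $\lambda$ is the Debye length. The Knudsen number $\alpha\in(0,1]$ and the trap lifetime $\varepsilon\in[0,\varepsilon_0]$ may be arbitrarily small.

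The trap model goes back to Goudon, Miljanovi\'c and Schmeiser \cite{GMS07}. The limit $\alpha\to0$ leads to drift-diffusion equations with trap-assisted recombination, and $\varepsilon\to0$ leads to the Shockley--Read--Hall rate. At the drift-diffusion level, Fellner and Kniely \cite{FK17} proved exponential convergence to equilibrium uniformly in $\varepsilon$. They named the self-consistent potential as the main remaining difficulty, and included it in \cite{FK21}.

The goal of this paper is to prove such uniform convergence for the kinetic equations themselves. The new obstacle is that the entropy production vanishes at every local equilibrium, so no entropy-entropy production (EEP) inequality holds at a fixed time. Hypocoercivity methods \cite{Vil09} overcome this for linear equations. With a Coulomb field they have been applied near equilibrium or for weak coupling \cite{HJ13,HT16,HR18}, and to the linearised and the one-dimensional problem \cite{ADLT21}. For large data, Bouchut and Dolbeault \cite{BD95} proved convergence of the Vlasov--Poisson--Fokker--Planck system without a rate. One-band models with Pauli exclusion are studied in \cite{NS05,Tos26}, and a recombination model without field in \cite{NS16}. We know of no earlier rate for arbitrary data and a self-consistent Coulomb field in three dimensions.

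\medskip
We treat a generalisation of \eqref{trap}. Let the state space $S$ consist of $N_b\ge1$ copies of $B$ (a flat $m$-dimensional torus of volume one) and of finitely many trap levels, possibly none, each of measure one. Put $w=1$ on the bands and $w=\varepsilon$ on the traps. We consider
\begin{equation}\label{sys}
w\,\partial_tf+\alpha^{-1}\big(v\cdot\nabla_xf+\nabla\psi\cdot\nabla_kf\big)=Q(f),\qquad
\lambda^2\Delta\psi=n-C,\qquad n=\int_Swf\,ds,
\end{equation}
where the transport terms are absent on the traps and, with primes denoting evaluation at $s'$,
\[
Q(f)(s)=\int_S\big(e^{-\omega}f'(1-f)-e^{-\omega'}f(1-f')\big)\,\sigma(x,s,ds').
\]
The position $x$ lies in $\Omega$, which is either the torus $\T^m$ or a bounded connected Lipschitz domain with outer normal $\nu$. A relatively open, possibly empty set $\Gamma\subset\partial\Omega$ represents contacts in thermal equilibrium. On $\Gamma$ we prescribe $\psi=\psi_D$ and the incoming values $f=F(\omega-\psi_D)$, where $F(r)=(1+e^r)^{-1}$. The rest of the boundary is reflecting, with $\nu\cdot\nabla\psi=0$. Let $V$ be the space of $H^1(\Omega)$-functions vanishing on $\Gamma$. We assume the following.
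\begin{itemize}
\item[(A1)] The energy $\omega$ is smooth on each band and has a non-degenerate local minimum on the first band.
\item[(A2)] The non-negative measure $\sigma(x,s,ds')\,ds$ is symmetric. There are $\sigma_0,\sigma_1>0$ such that $\sigma(x,s,S)\le\sigma_1\alpha^{-2}$ and, for all bounded $g$ with mean value $\bar g$ over $S$,
\[
\iint(g-g')^2\,\sigma(x,s,ds')\,ds\ge\sigma_0\int_S(g-\bar g)^2\,ds .
\]
\item[(A3)] $C\in L^\infty(\Omega)$ and $\psi_D\in W^{1,\infty}(\Omega)$. For some $q>\max(m,2)$, the Poisson problem maps bounded sets of right-hand sides in $L^\infty$ to bounded sets in $W^{1,q}$.
\item[(A4)] If $\Gamma=\emptyset$, then $\psi_D=0$ and $0<\int_\Omega C<N_b|\Omega|$.
\end{itemize}
System \eqref{trap} satisfies (A2) if the scattering rates are bounded and the $\gamma_b$ are bounded and uniformly positive. In that case no lower bound on the scattering is needed, so kernels concentrated on energy shells are allowed. A single band without traps satisfies (A2) if its kernel is uniformly positive and obeys the upper bound. Assumption (A3) holds on the torus, and on smooth domains if $\Gamma$ is a union of boundary components. For mixed boundary conditions see \cite{Gro89,DKR15}.

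A \emph{state} is a measurable function $f:\Omega\times S\to[0,1]$, together with its potential $\psi\in\psi_D+V$. If $\Gamma=\emptyset$, we require $\int n=\int C$ and normalise $\int\psi=0$. The equilibrium $f_\infty=F(\omega-\psi_\infty)$ is constructed in Proposition \ref{equil}. The relative entropy and its production are
\begin{align*}
E&=\int_\Omega\int_Sw\,h(f|f_\infty)\,ds\,dx+\frac{\lambda^2}2\|\nabla(\psi-\psi_\infty)\|_2^2,
\qquad h(a|b)=a\ln\frac ab+(1-a)\ln\frac{1-a}{1-b},\\
D&=\int_\Omega\mathfrak d\,dx+\frac1\alpha\sum_{\rm bands}\int_{\Gamma\times B}(v\cdot\nu)_+\,h\big(f_\Gamma|F(\omega-\psi_D)\big).
\end{align*}
Here $f_\Gamma$ is the trace of $f$, and $\mathfrak d=-\int_SQ(f)\big(\ln\frac f{1-f}+\omega\big)ds\in[0,\infty]$ is understood in the symmetrised form \eqref{dsym}.

\begin{definition}\label{weak}
An \emph{entropy solution} of \eqref{sys} is a distributional solution, consisting of states $f(t)$ for $t\ge0$, with the following properties.
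\begin{itemize}
\item[(i)] On each band there is $f_\Gamma\in[0,1]$, equal to $F(\omega-\psi_D)$ where $v\cdot\nu<0$, such that
\[
\int f\,(\alpha\partial_t\varphi+v\cdot\nabla_x\varphi+\nabla\psi\cdot\nabla_k\varphi)+\alpha Q(f)\varphi=\int_{(0,\infty)\times\Gamma\times B}(v\cdot\nu)f_\Gamma\,\varphi
\]
for all $\varphi\in C_c^\infty((0,\infty)\times(\Omega\cup\Gamma)\times B)$.
\item[(ii)] $\alpha\frac d{dt}\int n\zeta=\int j\cdot\nabla\zeta$ for all $\zeta\in V$, where $j=\sum_{\rm bands}\int_Bvf\,dk$.
\item[(iii)] $E(t_1)+\int_{t_0}^{t_1}D\,dt\le E(t_0)$ for all $0\le t_0\le t_1$.
\end{itemize}
\end{definition}

For classical solutions, (iii) follows on multiplying \eqref{sys} by $\ln\frac f{1-f}+\omega-\psi$. Properties (ii) and (iii) hold for every reflection law that preserves $\omega$ and the measure $|v\cdot\nu|\,dk$. Nothing else about the walls will be used. For completeness, the Appendix constructs entropy solutions for all periodic data.

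\begin{theorem}[Time-averaged EEP-inequality]\label{eep}
Assume (A1)--(A4). There is a constant $K$, independent of $\alpha\in(0,1]$ and $\varepsilon\in[0,\varepsilon_0]$, such that every entropy solution satisfies, for all $t\ge0$,
\[
\int_t^{t+\alpha}\Big(E+\|f-f_\infty\|_{L^2(\Omega\times S)}^2\Big)\,dt'\le K\int_t^{t+\alpha}D\,dt' .
\]
The constant depends on the kernel $\sigma$ only through $\sigma_0$ and $\sigma_1$.
\end{theorem}

\begin{theorem}[Exponential convergence]\label{conv}
Under the same assumptions, with $\kappa=\ln(1+1/K)$, every entropy solution satisfies
\[
E(t)\le E(0)\,e^{-\kappa(t-\alpha)}\qquad\text{for all }t\ge0 .
\]
In particular, $\iint w\,(f-f_\infty)^2+\|\nabla(\psi-\psi_\infty)\|_2^2$ decays at the rate $\kappa$.
\end{theorem}

Our second model has Boltzmann statistics, as in \cite{FK17}, and a single parabolic band. On $\T^3\times\R^3$, with $|\T^3|=1$, it reads
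\begin{equation}\label{vp}
\partial_tf+\alpha^{-1}\big(v\cdot\nabla_xf+\nabla\psi\cdot\nabla_vf\big)=\alpha^{-2}Q(f),\qquad\Delta\psi=n-C,\qquad n=\int_{\R^3}f\,dv,
\end{equation}
where
\[
Q(f)=\nabla_v\cdot(\nabla_vf+vf)\qquad\text{or}\qquad Q(f)=nM-f,\qquad M=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]
The doping $C$ is smooth and $\int n=\int C>0$. The Debye length has been absorbed into the arbitrary size of $n$ and $C$. The equilibrium is $f_\infty=n_\infty M$, where $n_\infty=e^{\psi_\infty}$ and $\psi_\infty$ is the smooth solution of $\Delta\psi_\infty=e^{\psi_\infty}-C$. This model is considerably harder than \eqref{sys}: the density is unbounded, and the entropy does not prevent the field energy from concentrating.

In order to cover weak solutions, we also allow a regularised interaction. Let $G$ be the periodic Green function of $-\Delta$, shifted so that $G\ge1$. Put $G_0=G$ and, for $0<\delta\le\frac18$,
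\[
G_\delta=G*\eta_\delta,\qquad\eta_\delta(x)=(2\pi\delta^2|x|)^{-1}1_{|x|<\delta}.
\]
We replace the Poisson equation by
\begin{equation}\label{reg}
\psi=\psi_\infty-u,\qquad u=G_\delta*\rho,\qquad\rho=n-n_\infty,
\end{equation}
which changes nothing if $\delta=0$. For this model we set
\[
E=\iint f\ln\frac f{f_\infty}+\frac12\int\rho u,\qquad D=-\frac1{\alpha^2}\iint Q(f)\ln\frac fM .
\]
By a \emph{classical solution} we mean a smooth positive $f$ that decays rapidly in $v$ together with its derivatives, and for which $\ln f$ grows at most polynomially, locally uniformly in time. Such solutions satisfy $\frac d{dt}E=-D$.

\begin{theorem}[Boltzmann statistics in three dimensions]\label{main}
There are constants $K$ and $\kappa=\ln(1+1/K)$, depending only on $C$, such that for all $\alpha\in(0,1]$ and $\delta\in[0,\frac18]$ every classical solution satisfies
\[
E(t+\alpha)\le\frac K\alpha\int_t^{t+\alpha}D\,dt'\qquad\text{and}\qquad E(t)\le E(0)\,e^{-\kappa(t-\alpha)}.
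\]
In particular, $\|f-f_\infty\|_1^2+\|\nabla(\psi-\psi_\infty)\|_2^2$ decays at the rate $\kappa$.
\end{theorem}

\begin{remark}
For $\delta>0$ the force is bounded and is one derivative smoother than $n$, so classical solutions are global. Weak or renormalised solutions for data of finite entropy are constructed by smoothing the data and the kernel and passing to the limit, cf.\ \cite{DL88}. The entropy is weakly lower semicontinuous and the constants do not depend on $\delta$. Hence every limit of our approximations, with initial entropies converging to $E(0)$, obeys the decay estimate of Theorem \ref{main}.
\end{remark}

\begin{remark}
Both constants $K$ come from compactness arguments and are therefore not explicit, unlike those in \cite{FK17}. We do not treat an applied bias, uniformity in $\lambda$, or two types of carriers with Boltzmann statistics.
\end{remark}

Several of our tools come from earlier work. Time averaging combined with the Ne\v cas--Lions inequality was developed for linear kinetic equations in \cite{AAMN24,CLW23}. The transport functional in Proposition \ref{ot}, and its basic differential inequality, were introduced by Lu \cite{Lu26} for the linear Langevin equation. The gain of integrability that we extract from it is in the spirit of Serre \cite{Ser18}. The functional in Proposition \ref{mor} is of interaction Morawetz type, cf.\ \cite{Per96,CKSTT04}. Our contribution is the treatment of the self-consistent field. It rests on moments that close exactly at all Fermi--Dirac states, on a Ne\v cas inequality with a large drift, and on a three-body term that bounds the concentrated field energy.

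\medskip
\underline{Outline:} Section \ref{s2} studies the equilibrium of \eqref{sys}, and Section \ref{s3} contains three lemmata. Theorems \ref{eep} and \ref{conv} are proven in Section \ref{s4}. Section \ref{s5} provides two estimates against concentration for \eqref{vp}, and Section \ref{s6} proves Theorem \ref{main}. We write $a\ls b$ if $a\le Kb$ with $K$ independent of the solution, of $\alpha,\varepsilon,\delta$, and of the parameters $L,\Lambda$ of Section \ref{s5}. The symbol $\asymp$ stands for two-sided bounds of this kind.

\section{Properties of the equilibrium}\label{s2}

For $\mu\in[-\infty,\infty]$ put $F_\mu=F(\omega-\mu)$ and $N(\mu)=\int_SwF_\mu\,ds$. Since $0\le n\ls1$, assumption (A3) bounds the potentials of all states in $W^{1,q}(\Omega)$, and hence in $L^\infty(\Omega)$.

\begin{proposition}\label{equil}
The problem $\lambda^2\Delta\psi_\infty=N(\psi_\infty)-C$ has a unique solution $\psi_\infty\in\psi_D+V$, and $\|\psi_\infty\|_{W^{1,q}}\ls1$. Moreover, every state satisfies
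\begin{equation}\label{upper}
E\ls\|f-f_\infty\|_{L^2(\Omega\times S)}^2+\|\nabla(\psi-\psi_\infty)\|_2^2\ls1 .
\end{equation}
\end{proposition}

\begin{proof}
We minimise the strictly convex functional $\int\frac{\lambda^2}2|\nabla\psi|^2+\mathcal N(\psi)-C\psi$, where $\mathcal N'=N$. It is coercive by Poincar\'e's inequality and, if $\Gamma=\emptyset$, by (A4). Since $N$ is bounded, (A3) bounds $\psi_\infty$ in $W^{1,q}$, up to its mean value if $\Gamma=\emptyset$. In that case $\int N(\psi_\infty)=\int C$. Uniformly in $\varepsilon$ we have $N(\mu)\to0$ as $\mu\to-\infty$ and $\liminf_{\mu\to\infty}N(\mu)\ge N_b$, so (A4) bounds the mean value as well. Thus $f_\infty$ stays away from $0$ and $1$, and \eqref{upper} follows from $h(a|b)\le(a-b)^2/(b(1-b))$.
\end{proof}

The next lemma compares a state with the Fermi--Dirac distributions formed with its \emph{own} potential.

\begin{lemma}\label{static}
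Let $c\in[-\infty,\infty]$ if $\Gamma=\emptyset$, and let $c=0$ otherwise. Every state satisfies
\[
\|f-f_\infty\|_{L^2(\Omega\times S)}+\|\nabla(\psi-\psi_\infty)\|_2\ls\|f-F_{\psi+c}\|_{L^2(\Omega\times S)} .
\]
\end{lemma}

\begin{proof}
If $\Gamma=\emptyset$ and $|c|$ exceeds a suitable constant, then (A4) gives
\[
\Big|\iint w(f-F_{\psi+c})\Big|=\Big|\int C-N(\psi+c)\Big|\gtrsim1,
\]
and the claim follows from \eqref{upper}. Otherwise $z=\psi+c-\psi_\infty\in V$ is uniformly bounded. Testing the difference of the two Poisson equations with $z$ gives
\[
\lambda^2\|\nabla z\|_2^2+\iint w\,(F_{\psi+c}-f_\infty)z=\iint w\,(F_{\psi+c}-f)z .
\]
The integrand on the left is non-negative, and it is $\gtrsim z^2$ on the bands. Hence $\|z\|_{H^1}\ls\|f-F_{\psi+c}\|_{L^2}$. Finally, $|F_{\psi+c}-f_\infty|\le|z|$.
\end{proof}

\section{Some technical lemmata}\label{s3}

\begin{lemma}[Collisions]\label{coll}
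For every state there is a measurable $\mu:\Omega\to[-\infty,\infty]$ such that, a.e.\ in $\Omega$,
\[
\|f-F_\mu\|_{L^2(S)}^2+\alpha^2\|Q(f)\|_{L^2(S)}^2\ls\mathfrak d .
\]
\end{lemma}

\begin{proof}
Put $A=f+e^{-\omega}(1-f)\asymp1$, $g=f/A\in[0,1]$ and $\ell(g)=\ln\frac g{1-g}$. Then $\ell(g)=\ln\frac f{1-f}+\omega$, and the integrand of $Q(f)$ equals $AA'(g'-g)$. Therefore
\begin{equation}\label{dsym}
\mathfrak d=\frac12\iint AA'(g-g')\big(\ell(g)-\ell(g')\big)\,\sigma\,ds\gtrsim\iint(g-g')^2\,\sigma\,ds ,
\end{equation}
where the first integrand is zero if $g=g'$. Now $f=F_{\ell(g)}$ is a uniformly Lipschitz function of $g$. With $\mu=\ell(\bar g)$, the first bound follows from the lower estimate in (A2). The second follows from the upper estimate and the Cauchy--Schwarz inequality.
\end{proof}

We write $\la\cdot\ra$ for the integral over the first band. The following lemma also applies to $\omega=|k|^2/2$ on $\R^m$.

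\begin{lemma}[Closed moments]\label{mom}
There are smooth compactly supported functions $\chi_0(k)$ and $\chi=(\chi_1,\dots,\chi_m)(k)$, and an increasing homeomorphism $P:[-\infty,\infty]\to[0,1]$, such that for all $\mu$
\begin{gather*}
\la\chi_0F_\mu\ra=P(\mu),\qquad\la\chi_iv_lF_\mu\ra=P(\mu)\delta_{il},\qquad\la\partial_l\chi_i\,F_\mu\ra=P'(\mu)\delta_{il},\\
\la\chi F_\mu\ra=\la\chi_0vF_\mu\ra=\la\nabla\chi_0\,F_\mu\ra=0 .
\end{gather*}
Moreover, $P$ is smooth on $\R$, $P'(\mu)\asymp e^{-|\mu|}$ and $|P''|\le P'$.
\end{lemma}

\begin{proof}
Near the non-degenerate minimum, the level sets $\Sigma_r=\{\omega=r\}$ are smooth closed hypersurfaces for $r$ in some open interval. Their normals $v/|v|$ span $\R^m$ and have integral zero. In particular,
\[
a_0(r)=\int_{\Sigma_r}\frac{dS}{|v|}\qquad\text{and}\qquad a(r)=\int_{\Sigma_r}v\otimes v\,\frac{dS}{|v|}
\]
are positive and positive definite, respectively. Choose a smooth probability density $\eta$ with compact support in that interval. Put $\chi_0=\eta(\omega)/a_0(\omega)$ and $\chi=\eta(\omega)a(\omega)^{-1}v$ near the minimum, and zero elsewhere. With $P(\mu)=\int\eta(r)F(r-\mu)\,dr$, the identities follow from the coarea formula and integration by parts. The bounds on $P$ follow from $F'=-F(1-F)$.
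\end{proof}

Suppose that $\partial_\tau f+v\cdot\nabla_xf+\nabla\psi\cdot\nabla_kf=\mathfrak q$ and $f=F_\mu+r$ with measurable $\mu=\mu(\tau,x)$. Then Lemma \ref{mom} gives, in the sense of distributions,
\begin{equation}\label{moments}
\begin{aligned}
\partial_\tau P(\mu)&=-\partial_\tau\la\chi_0r\ra-\nabla\cdot\la\chi_0vr\ra+\nabla\psi\cdot\la\nabla\chi_0\,r\ra+\la\chi_0\mathfrak q\ra,\\
\partial_iP(\mu)-P'(\mu)\partial_i\psi&=-\partial_\tau\la\chi_ir\ra-\nabla\cdot\la\chi_ivr\ra+\nabla\psi\cdot\la\nabla\chi_i\,r\ra+\la\chi_i\mathfrak q\ra .
\end{aligned}
\end{equation}

Put $O=(0,1)\times\Omega$. We shall use the inequality of Ne\v cas \cite{Nec66}: for $1<s<\infty$ and $y\in L^s(O)$ with mean value $\bar y$,
\begin{equation}\label{necas}
\|y-\bar y\|_{L^s(O)}\le K_s\|\nabla_{\tau,x}y\|_{W^{-1,s}(O)} .
\end{equation}
Since $q>\max(m,2)$, the embedding
\begin{equation}\label{emb}
H^1(O)\subset L^2\big(0,1;L^{2q/(q-2)}(\Omega)\big)
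\end{equation}
is compact. This follows by interpolating between Rellich's theorem in $L^2(O)$ and Sobolev's inequality in $x$.

\begin{lemma}[Ne\v cas inequality with a drift]\label{drift}
For every $R$ there is a constant $K$ with the following property. Let $\beta:O\to\R^{1+m}$ have norm at most $R$ in $L^\infty(0,1;L^q(\Omega))$. Let $y\in L^2(O)$, with $\bar y=0$ if $\Gamma=\emptyset$. If
\[
\Big|\int_Oy\,(\nabla_{\tau,x}\zeta+\beta\zeta)\Big|\le\varrho\,\|\zeta\|_{H^1(O)}\qquad\text{for all }\zeta\in C_c^\infty((0,1)\times(\Omega\cup\Gamma)),
\]
then $\|y\|_{L^2(O)}\le K\varrho$.
\end{lemma}

\begin{proof}
Otherwise there are $y_i,\beta_i,\varrho_i$ with $\|y_i\|_2=1$ and $\varrho_i\to0$. By \eqref{emb}, the products $y_i\beta_i$ are precompact in $H^{-1}(O)$, and hence so are the gradients $\nabla_{\tau,x}y_i$. By \eqref{necas}, a subsequence satisfies $y_i\to y$ strongly and $\beta_i\rightharpoonup\beta$ weakly in $L^2(O)$. In the limit, $\|y\|_2=1$, $y\in W^{1,1}(O)$, $\nabla_{\tau,x}y=y\beta$, and $y$ has zero trace on $(0,1)\times\Gamma$.

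For $\theta>0$ it follows that $|\nabla_{\tau,x}\ln(1+y_\pm/\theta)|\le|\beta|$. These logarithms vanish on $(0,1)\times\Gamma$. If $\Gamma=\emptyset$, they vanish on a fixed set of positive measure, because $\bar y=0$. By Poincar\'e's inequality they stay bounded in $L^1(O)$ as $\theta\to0$. Thus $y_\pm=0$, a contradiction.
\end{proof}

\section{EEP-inequality and convergence for the trap-assisted model}\label{s4}

\begin{proof}[\bf Proof of Theorem \ref{eep}]
We use the time variable $\tau=(t'-t)/\alpha\in(0,1)$ and put $\varrho^2=\int_0^1D\,d\tau$. On the first band, $f$ solves the transport equation with source $\mathfrak q=\alpha Q(f)$. Write $f=F_\mu+r$ as in Lemma \ref{coll}. That lemma and the inequality $h(a|b)\ge2(a-b)^2$ give
\begin{equation}\label{small}
\|r\|_{L^2(O\times S)}^2+\|\mathfrak q\|_{L^2(O\times S)}^2+\int_{(0,1)\times\Gamma}\big\la|v\cdot\nu|\,(f_\Gamma-F_{\psi_D})^2\big\ra\ls\varrho^2 .
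\end{equation}
Since $\int_BvF_\mu\,dk=0$ on each band, we have $\|j\|_{L^2(O)}\ls\varrho$. By Definition \ref{weak}(ii), $\lambda^2\int\nabla\partial_\tau\psi\cdot\nabla\zeta=-\int j\cdot\nabla\zeta$ for $\zeta\in V$. Hence
\begin{equation}\label{psit}
\|\partial_\tau\psi\|_{L^2(O)}\ls\varrho .
\end{equation}

Define $y=P(\mu)-P(\psi+c)$ with a constant $c$. If $\Gamma\ne\emptyset$, we take $c=0$. If $\Gamma=\emptyset$, we use the intermediate value theorem to choose $c\in[-\infty,\infty]$ such that $\bar y=0$. Because $|P''|\le P'$, we can write
\[
P'(\mu)-P'(\psi+c)=\theta y\qquad\text{with }|\theta|\le1 .
\]

Let $\zeta$ be as in Lemma \ref{drift}, and insert $\varphi=\zeta\chi_i$ into Definition \ref{weak}(i). By \eqref{small}, \eqref{emb} and the trace theorem, all terms containing $r$, $\mathfrak q$ or $f_\Gamma-F_{\psi_D}$ are $\ls\varrho\|\zeta\|_{H^1(O)}$. Up to such errors, Lemma \ref{mom} gives
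\[
\int_OP(\mu)\partial_i\zeta+P'(\mu)\partial_i\psi\,\zeta=\int_{(0,1)\times\Gamma}P(\psi_D)\nu_i\zeta=\int_OP(\psi+c)\partial_i\zeta+P'(\psi+c)\partial_i\psi\,\zeta .
\]
The second equality is an exact integration by parts. In the same way, $\varphi=\zeta\chi_0$ gives $|\int_OP(\mu)\partial_\tau\zeta|\ls\varrho\|\zeta\|_{H^1(O)}$. By \eqref{psit}, this bound also holds with $P(\psi+c)$ in place of $P(\mu)$.

Thus Lemma \ref{drift} applies with $\beta=(0,\theta\nabla\psi)$ and yields $\|y\|_{L^2(O)}\ls\varrho$. Since $\partial_\mu F_\mu\ls e^{-|\mu|}\ls P'(\mu)$ on all of $S$, we obtain
\[
\|f-F_{\psi+c}\|_{L^2(O\times S)}\ls\|r\|_{L^2(O\times S)}+\|y\|_{L^2(O)}\ls\varrho .
\]
Lemma \ref{static} and \eqref{upper}, integrated over $\tau$, complete the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{conv}]
The entropy is non-increasing, so Theorem \ref{eep} gives
\[
\alpha E(t+\alpha)\le K\big(E(t)-E(t+\alpha)\big).
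\]
For $\alpha\le1$ we have $1+\alpha/K\ge(1+1/K)^\alpha=e^{\kappa\alpha}$. Hence $E(t+\alpha)\le e^{-\kappa\alpha}E(t)$, and the estimate follows by iteration. The last assertion follows from $h(a|b)\ge2(a-b)^2$.
\end{proof}

\section{Two preliminary propositions}\label{s5}

From now on, $f$ is a classical solution of \eqref{vp} with the potential \eqref{reg}, and $\tau=t/\alpha$. For both collision operators, the moments $j=\int vf\,dv$ and $\Pi=\int v\otimes vf\,dv$ satisfy
\begin{equation}\label{fluid}
\partial_\tau n+\nabla\cdot j=0,\qquad\partial_\tau j+\nabla\cdot\Pi=n(\nabla\psi_\infty-\nabla u)-j/\alpha .
\end{equation}

We identify $z\in\T^3$ with its shortest representative and put $|z|_\delta=\max(|z|,\delta)$. By Newton's theorem,
\begin{equation}\label{kernel}
G_\delta(z)\asymp\frac1{|z|_\delta},\qquad-\nabla G_\delta(z)=\frac z{4\pi|z|\,|z|_\delta^2}+O(1).
\end{equation}
In particular, $|z||\nabla G_\delta(z)|\ls G_\delta(z)$. The Fourier transform of $\eta_\delta$ at a frequency of length $\xi$ equals $2(1-\cos\delta\xi)/(\delta\xi)^2\in[0,1]$. Hence the quadratic form $\Phi(g)=\int g\,G_\delta*g$ satisfies
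\[
\|\nabla G_\delta*g\|_2^2\le\Phi(g)\ls\|g\|_{H^{-1}}^2 .
\]

We split the entropy as
\[
E=H_0+H+\tfrac12\Phi(\rho),\qquad H_0=\iint f\ln\frac f{nM},\qquad H=\int n\ln\frac n{n_\infty}.
\]
Define $U$ and $\Theta$ by $j=nU$ and $\Pi=n(U\otimes U+\Theta)$. Gaussians minimise the entropy for given first and second moments, so
\begin{equation}\label{micro}
\frac12\int n\big(|U|^2+\operatorname{tr}\Theta-3-\ln\det\Theta\big)\le H_0\le\alpha^2D .
\end{equation}
The last inequality is the Gaussian logarithmic Sobolev inequality in the Fokker--Planck case, and is immediate in the relaxation case. The Csisz\'ar--Kullback--Pinsker inequality and its weighted form \cite{BV05} give
\begin{equation}\label{ckp}
\begin{gathered}
\|f-f_\infty\|_1\ls\min(\sqrt E,1),\qquad\|(1+|v|^2)(f-f_\infty)\|_1\ls\sqrt E+E,\\
\|(1+|v|^2)(f-nM)\|_1\ls\sqrt{H_0}+H_0 .
\end{gathered}
\end{equation}

For $L\ge L_0:=e^{12}(1+\max n_\infty)^2$, we separate the concentrated part of the density:
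\[
\rho=p_L+b_L,\qquad p_L=n1_{n>L},\qquad S_L=\int p_L\ln n .
\]
Elementary bounds on $n\ln(n/n_\infty)-n+n_\infty$ show that
\begin{equation}\label{split}
\|p_L\|_1\le S_L\ls E,\qquad|b_L|\le L,\qquad\|b_L\|_2^2\ls LE,\qquad\Phi(p_L)\ls\Phi(\rho)+\|b_L\|_2^2\ls LE .
\end{equation}
Let $W$ be the quadratic Wasserstein distance between $n$ and $n_\infty$. Spreading $p_L$ uniformly over the torus costs at most $\|p_L\|_1$. The Wasserstein distance of any density to $n_\infty$ is at most $2(\min n_\infty)^{-1/2}$ times their $\dot H^{-1}$-distance \cite{Pey18}. Therefore
\begin{equation}\label{low}
W^2\ls\|b_L\|_{H^{-1}}^2+S_L,\qquad\Phi(\rho)\ls\|b_L\|_{H^{-1}}^2+\Phi(p_L).
\end{equation}
Taking $L=L_0$ gives $W^2\ls E$.

The first proposition reduces concentration of the field energy to concentration of the entropy.

\begin{proposition}[Three-body estimate]\label{mor}
There are functions $\mathcal A(\tau)$ and $Z(\tau)\ge0$ such that $|\mathcal A|\ls E$,
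\begin{equation}\label{mor1}
Z\le K\frac{d\mathcal A}{d\tau}+K'(E+D)
\end{equation}
with constants $K,K'$ depending only on $C$, and
\begin{equation}\label{mor2}
\Phi(p_L)\ls\Lambda^{-1}Z+\Lambda S_L\qquad\text{for all }L\ge L_0,\ \Lambda\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
Fix an even function $Y\in C^\infty(\T^3\setminus\{0\})$ with $Y(z)=|z|$ for $|z|\le\frac14$. Put $a=Y*\rho$ and $\mathcal A=\int j\cdot\nabla a$. Since $\|\nabla a\|_\infty\ls\|\rho\|_1$, \eqref{micro} and \eqref{ckp} give $|\mathcal A|\ls E$. Let $g=f-f_\infty$, and let primes denote evaluation at $(x',v')$. From \eqref{fluid} and $\nabla n_\infty=n_\infty\nabla\psi_\infty$ we obtain
\begin{multline*}
\frac{d\mathcal A}{d\tau}=\frac12\iint gg'\,(v-v')\cdot\nabla^2Y(x-x')(v-v')\\
+\int\big(\rho\nabla\psi_\infty-n_\infty\nabla u-j/\alpha\big)\cdot\nabla a+X(\rho,\rho,\rho),
\end{multline*}
where $X(g_1,g_2,g_3)=-\int g_1\,(\nabla G_\delta*g_2)\cdot(\nabla Y*g_3)$. The middle term is $\ls E+D$ in absolute value.

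\medskip\noindent\textbf{Step 1: The kinetic term.}
The matrix $\nabla^2Y$ is the sum of a bounded part and a positive semidefinite part of size at most $1/|z|$. By \eqref{ckp}, the bounded part contributes at most a multiple of $\|(1+|v|^2)g\|_1\|g\|_1\ls E$.

In the other part, only pairs with $gg'<0$ contribute negatively. With $A_\pm=\int(1+|v|^2)g_\pm\,dv$, their contribution is at most a multiple of
\[
\iint\frac{A_+(x)A_-(x')}{|x-x'|}\ls\|A_+\|_1\|A_-\|_2 .
\]
Since $g_-\le f_\infty$ and $\iint g_-^2/f_\infty\le2E$, we have $\|A_-\|_2\ls\min(\sqrt E,1)$. By \eqref{ckp}, the product is $\ls E$.

\medskip\noindent\textbf{Step 2: The force term.}
Write $p=p_{L_0}$ and $b=b_{L_0}$, so that
\[
X(\rho,\rho,\rho)=X(b,\rho,\rho)+X(p,b,\rho)+X(p,p,b)+X(p,p,p).
\]
By \eqref{split}, $|X(b,\rho,\rho)|\ls\|b\|_2\|\nabla u\|_2\ls E$ and $|X(p,b,\rho)|\ls\|p\|_1\ls E$. Symmetrising in the two copies of $p$ gives $|X(p,p,b)|\ls\|\nabla^2Y*b\|_\infty\Phi(p)\ls E$. The same symmetrisation gives
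\[
X(p,p,p)=-\frac12\iiint p(x)p(y)p(z)\,\nabla G_\delta(x-y)\cdot\big(\nabla Y(x-z)-\nabla Y(y-z)\big).
\]
Let $d$ be the diameter of $\{x,y,z\}$. If $d>\frac14$, then either $|x-y|\ge\frac18$, or the segment from $x$ to $y$ has distance at least $\frac18$ from $z$. Hence these triples contribute at most a multiple of $\|p\|_1\Phi(p)\ls E$. The same holds for the bounded remainder in \eqref{kernel}.

If $d\le\frac14$, the three points form a Euclidean triangle. With $\gamma$ its angle at $z$,
\[
(x-y)\cdot\big(\nabla Y(x-z)-\nabla Y(y-z)\big)=\big(|x-z|+|y-z|\big)(1-\cos\gamma)\ge0 .
\]
If $|x-y|=d$, then $\gamma\ge\pi/3$ and this expression is at least $d/2$. By symmetry in $x,y,z$, we obtain \eqref{mor1} with
\[
Z=\iiint_{d\le1/4}\frac{p(x)p(y)p(z)}{\max(d,\delta)^2}.
\]

\medskip\noindent\textbf{Step 3: Proof of \eqref{mor2}.}
Let $N_r(y)=\int_{B_r(y)}p_L$. From $p_L\le p$, \eqref{kernel} and Fubini's theorem we get
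\[
\int p_L\int_\delta^{1/8}\Big(\frac{N_r}r\Big)^2\frac{dr}r\,dy\ls Z,\qquad
\Phi(p_L)\ls\|p_L\|_1^2+\int p_L\int_\delta^{1/8}\frac{N_r}r\,\frac{dr}r\,dy .
\]
We insert the pointwise bound
\[
\frac{N_r}r\le\frac1\Lambda\Big(\frac{N_r}r\Big)^2+\Lambda\,1_{N_r>r^2}+r .
\]
Chebyshev's inequality gives $|\{N_r>r^2\}|\ls r\|p_L\|_1$. Distinguishing whether or not $p_L>r^{-1/2}$, we find
\[
\int_0^1\int p_L1_{N_r>r^2}\,dy\,\frac{dr}r\ls\int p_L\int_0^11_{p_L>r^{-1/2}}\frac{dr}r\,dy+\|p_L\|_1\int_0^1r^{1/2}\frac{dr}r\ls S_L .
\]
Since $\|p_L\|_1^2\ls S_L$, this proves \eqref{mor2}.
\end{proof}

The second proposition controls the entropy of the density, with a gain at large values of $n$.

\begin{proposition}[Transport estimate]\label{ot}
There are functions $\mathcal B(\tau)$ and $\Xi(\tau)\ge0$ such that $|\mathcal B|\ls\sqrt{DE}$ and, for all $L\ge L_0$,
\begin{align}
\frac{d\mathcal B}{d\tau}+H+\Xi&\ls D+\sqrt{DE}+LW\sqrt E+\Phi(p_L),\label{ot1}\\
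S_L&\ls D+L^{-1/7}\,\Xi .\label{ot2}
\end{align}
\end{proposition}

\begin{proof}
Both $n$ and $n_\infty$ are smooth and positive. By \cite{CE99}, the optimal map from $n$ to $n_\infty$ is a smooth diffeomorphism $T=x-\xi$ with
\[
\xi=\nabla\phi,\quad\phi\text{ periodic},\qquad\nabla T>0,\qquad n=n_\infty(T)\det\nabla T,\qquad W^2=\int n|\xi|^2,\qquad|\xi|\le1 .
\]
It depends smoothly on $\tau$ by the implicit function theorem. Following \cite{Lu26}, we put $\mathcal B=\int j\cdot\xi$. Then $|\mathcal B|\le W\sqrt{2H_0}\ls\sqrt{DE}$. With $\dot T=\partial_\tau T+\nabla T\,U$, \eqref{fluid} gives
\begin{equation}\label{dB}
\frac{d\mathcal B}{d\tau}=\int nU\cdot(U-\dot T)+\int n\,\Theta:(I-\nabla T)+\int n\nabla\psi_\infty\cdot\xi-\int n\nabla u\cdot\xi-\frac{\mathcal B}\alpha .
\end{equation}
By \eqref{micro}, the last term is $\ls\sqrt{DE}$.

\medskip\noindent\textbf{Step 1: The inertial term.}
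For every periodic $\zeta$, the integral $\int n\,\zeta(T)$ is constant in time. Hence $\int n\,\nabla\zeta(T)\cdot\dot T=0$. At a fixed time, choose $\zeta$ such that $\zeta\circ T=\partial_\tau\phi$. Then $\nabla\zeta(T)=-(\nabla T)^{-1}\partial_\tau T$, and consequently
\[
\int nU\cdot\dot T=\int n\,(\nabla T)^{-1}(\dot T-\partial_\tau T)\cdot\dot T=\int n\,(\nabla T)^{-1}\dot T\cdot\dot T\ge0 .
\]
So the first term of \eqref{dB} is at most $\int n|U|^2$.

\medskip\noindent\textbf{Step 2: The pressure.}
Put $z=\det\Theta\det\nabla T$, $\Psi(z)=3z^{1/3}-3-\ln z\ge0$ and $\Xi=\int n\Psi(z)$. The arithmetic-geometric mean inequality gives $\Theta:\nabla T\ge3z^{1/3}$, that is,
\[
\Theta:(I-\nabla T)\le(\operatorname{tr}\Theta-3-\ln\det\Theta)-\ln\det\nabla T-\Psi(z).
\]
Moreover, $\int n\ln\det\nabla T=H+\int n\,(\psi_\infty-\psi_\infty\circ T)$. By Taylor's formula for $\psi_\infty$ and \eqref{micro}, the first three terms of \eqref{dB} add up to at most $2H_0-H-\Xi+KW^2$. Note that $W^2\ls W\sqrt E$.

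\medskip\noindent\textbf{Step 3: The force.}
We split $n=(n-p_L)+p_L$ and use $\|\nabla G_\delta*b_L\|_\infty\ls L$. This gives
\[
\Big|\int(n-p_L)\nabla u\cdot\xi\Big|+\Big|\int p_L(\nabla G_\delta*b_L)\cdot\xi\Big|\ls\sqrt L\,\|\nabla u\|_2W+L\|p_L\|_1^{1/2}W\ls LW\sqrt E .
\]
The remaining part of $-\int n\nabla u\cdot\xi$ is
\[
-\frac12\iint p_L(x)p_L(y)\,\nabla G_\delta(x-y)\cdot\big(\xi(x)-\xi(y)\big).
\]
Since $T$ is monotone and $\xi$ is periodic, $(x-y)\cdot(\xi(x)-\xi(y))\le|x-y|^2$. By \eqref{kernel}, this part is bounded from above by a multiple of $\Phi(p_L)$. This proves \eqref{ot1}.

\medskip\noindent\textbf{Step 4: Proof of \eqref{ot2}.}
Consider a point where $n>L$. If $\det\Theta\le n^{-1/2}$, then
\[
\operatorname{tr}\Theta-3-\ln\det\Theta\ge\tfrac12\ln n-3\ge\tfrac14\ln n .
\]
By \eqref{micro}, such points contribute at most $8H_0$ to $S_L$. Otherwise $z\ge\sqrt n/\max n_\infty\ge64$, and hence $\Psi(z)\ge z^{1/3}\gtrsim n^{1/6}\gtrsim L^{1/7}\ln n$.
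\end{proof}

\section{EEP-inequality and convergence for Boltzmann statistics}\label{s6}

\begin{proof}[\bf Proof of Theorem \ref{main}]
We have to show that $E|_{\tau=1}\le K\int_0^1D\,d\tau$. The decay estimate then follows as in the proof of Theorem \ref{conv}, and the last assertion follows from \eqref{ckp} and $\|\nabla u\|_2^2\le\Phi(\rho)$.

Suppose that no such $K$ exists. Then there are solutions $f_i$, with parameters $\alpha_i$ and $\delta_i$, such that $E_i:=E|_{\tau=1}>0$ and
\begin{equation}\label{contra}
\int_0^1D\,d\tau=o(E_i).
\end{equation}
We omit the index $i$ where no confusion can arise. By the entropy law, $E(\tau)=(1+o(1))E_i$ uniformly on $[0,1]$. Passing to a subsequence, we may assume that the collision operator is the same for all $i$, that $\delta_i\to\delta_*$, and that $E_i\to E_*\in[0,\infty]$. Fix $0\le\vartheta\in C_c^\infty(0,1)$ with $\int\vartheta=1$. For a non-negative quantity $X(\tau)$, write
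\[
[X]=\limsup_{i\to\infty}\frac1{E_i}\int_0^1\vartheta X\,d\tau .
\]
Then $[E]=1$ and $[D]=[H_0]=0$. We shall show that $[E]=0$.

\medskip\noindent\textbf{Step 1: There is no concentration.}
Multiply \eqref{mor1}, and \eqref{ot1} with $L=L_0$, by $\vartheta$ and integrate by parts in $\tau$. Using \eqref{split} and $W^2\ls E$, we obtain $[Z]+[\Xi]\ls1$. Now \eqref{ot2}, and \eqref{mor2} with $\Lambda=L^{1/14}$, give
\begin{equation}\label{noconc}
[S_L]\ls L^{-1/7},\qquad[\Phi(p_L)]\ls L^{-1/14}.
\end{equation}
In the next two steps we prove that, along a further subsequence,
\begin{equation}\label{claim}
\big[\|b_L\|_{H^{-1}}^2\big]=0\qquad\text{for every }L\ge L_0 .
\end{equation}
If $E_*=\infty$, this is clear because $|b_L|\le L$.

\medskip\noindent\textbf{Step 2: The case $E_*=0$.}
Here $\|p_L\|_1\ls E_i=o(\sqrt{E_i})$, while $b_L/\sqrt{E_i}$ is bounded in $L^2(\T^3)$. By \eqref{micro} and \eqref{ckp}, the fields $j/\alpha$ and $\Pi-nI$ are $o(\sqrt{E_i})$ in $L^1((0,1)\times\T^3)$. The continuity equation then shows that, along a subsequence, every Fourier coefficient of $\rho/\sqrt{E_i}$ converges uniformly in $\tau$. The limits are the coefficients of a time-independent function $\rho_*\in L^2(\T^3)$ with mean zero.

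The momentum equation reads
\[
\partial_\tau j+\nabla\cdot(\Pi-nI)+j/\alpha=-\nabla\rho+\rho\nabla\psi_\infty-n_\infty\nabla u-\rho\nabla u .
\]
For a fixed smooth vector field $\xi$, symmetrisation and \eqref{split} give $|\int\rho\nabla u\cdot\xi|\le K_\xi\Phi(|\rho|)\le K_\xi'E_i$. We divide the equation by $\sqrt{E_i}$ and pass to the limit. The result is
\[
\nabla\big(\rho_*/n_\infty+G_{\delta_*}*\rho_*\big)=0 .
\]
Multiplying the constant function in brackets by $\rho_*$ and integrating gives $\int\rho_*^2/n_\infty+\Phi(\rho_*)=0$. So $\rho_*=0$. Thus all Fourier coefficients of $b_L/\sqrt{E_i}$ tend to zero uniformly in $\tau$. Together with the $L^2$-bound, this proves \eqref{claim}.

\medskip\noindent\textbf{Step 3: The case $0<E_*<\infty$.}
Now $\int_0^1D\,d\tau\to0$. The renormalisation $\tilde f=f/(1+f)$ maps Maxwellians to Fermi--Dirac distributions, so Lemma \ref{mom} becomes applicable. Let $\omega=|v|^2/2$ and define $\mu$ by $nM=e^{\mu-\omega}$. Then $r=\tilde f-F_\mu$ satisfies $|r|\le\min(1,|f-nM|)$. By \eqref{ckp}, $r\to0$ in $L^2(O\times\R^3)$, where $O=(0,1)\times\T^3$.

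The function $\tilde f$ solves the transport equation with source $\mathfrak q=\alpha^{-1}Q(f)/(1+f)^2$. For $\varphi\in C_c^\infty(\R^3)$ we claim that
\[
\|\la\varphi\mathfrak q\ra\|_{L^1(\T^3)}\le K_\varphi\big(\sqrt D+D\big).
\]
In the relaxation case this follows from $\|f-nM\|_1\ls\alpha\sqrt D$. In the Fokker--Planck case put $J=\nabla_vf+vf$, so that $\iint|J|^2/f=\alpha^2D$. Integration by parts gives
\[
\la\varphi\mathfrak q\ra=-\frac1\alpha\Big\la\frac{\nabla\varphi\cdot J}{(1+f)^2}-\frac{2\varphi\,(J-vf)\cdot J}{(1+f)^3}\Big\ra,
\]
and the claim follows from the Cauchy--Schwarz inequality.

Fix $s\in(1,\frac43)$, so that $L^1(O)\subset W^{-1,s}(O)$. Since $\nabla\psi$ is bounded in $L^2(O)$, the right-hand sides of \eqref{moments} tend to zero in $W^{-1,s}(O)$. The term $P'(\mu)\nabla\psi$ is bounded in $L^2(O)$, and hence precompact in $W^{-1,s}(O)$. By \eqref{necas}, a subsequence of $P(\mu_i)$ converges a.e. The entropy bound makes the densities equi-integrable, so $n_i\to n$ a.e.\ and in $L^1(O)$. Moreover, $\nabla\psi_i\rightharpoonup\nabla\psi$ in $L^2(O)$, where $\psi=\psi_\infty-u$ and $u=G_{\delta_*}*(n-n_\infty)$. The limit satisfies
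\[
\partial_\tau P(\mu)=0,\qquad\nabla P(\mu)=P'(\mu)\nabla\psi .
\]
By the chain rule, the truncation of $\mu$ at the levels $\pm l$ has gradient $1_{|\mu|<l}\nabla\psi$, which is bounded in $L^2$ uniformly in $l$. Since $\int n>0$, the function $\mu$ is finite on a set of positive measure. Poincar\'e's inequality therefore shows that $\mu\in H^1(\T^3)$ and that $\mu-\psi$ is constant.

Thus $\ln(n/n_\infty)+u$ is constant. As $G_{\delta_*}>0$, the function $u$ is bounded below. Hence $n$ is bounded, and so is $u$. Multiplying by $n-n_\infty$ and integrating gives
\[
\int(n-n_\infty)\ln\frac n{n_\infty}+\Phi(n-n_\infty)=0,
\]
so $n=n_\infty$. Therefore $b_L\to0$ a.e., and \eqref{claim} follows by dominated convergence.

\medskip\noindent\textbf{Step 4: Conclusion.}
Insert \eqref{claim} and \eqref{noconc} into \eqref{low} and let $L\to\infty$. This gives $[W^2]=[\Phi(\rho)]=0$. We now integrate \eqref{ot1} against $\vartheta$ once more, with arbitrary fixed $L$. By \eqref{contra} and $|\mathcal B|\ls\sqrt{DE}$, the terms involving $\mathcal B$ and $D$ vanish in the limit. The term $LW\sqrt E$ vanishes as well, because $[W^2]=0$. Hence
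\[
[H]\ls[\Phi(p_L)]\ls L^{-1/14}.
\]
Letting $L\to\infty$ gives $[H]=0$. Thus $[E]\le[H_0]+[H]+\frac12[\Phi(\rho)]=0$, which contradicts $[E]=1$.
\end{proof}

\section*{Appendix: Existence of entropy solutions in the periodic case}

We show by standard arguments (cf.\ \cite{Pou90}) that for $\Omega=\T^m$ and $\varepsilon>0$, every state is the initial value of a global entropy solution of \eqref{sys}.

Fix $T>0$ and put $n_{\max}=\int_Sw\,ds$. Let $\mathcal K$ be the set of functions $n$ with
\[
0\le n\le n_{\max},\qquad\int n(t)=\int C,\qquad\|\partial_tn(t)\|_{H^{-1}}\le K_1 .
\]
This set is convex and compact in $C([0,T];H^{-1})$. For $n\in\mathcal K$, the field $\nabla\psi$ is continuous and uniformly log-Lipschitz in $x$. Its characteristic flow on each band is therefore unique, preserves the measure, and depends continuously on $n$.

The operator $Q$ is Lipschitz in $L^2$ and in $L^\infty$ on functions with values in $[0,1]$. For large $R$, the function $Rf+Q(f)/w$ takes values in $[0,R]$. Picard iteration along the characteristics thus gives a unique solution $f$ with values in $[0,1]$. By Gronwall's lemma, it depends continuously on $n$ in $C([0,T];L^2)$. Its density satisfies Definition \ref{weak}(ii), and so belongs to $\mathcal K$ if $K_1$ is large. Schauder's theorem yields a solution of \eqref{sys} on $[0,T]$, and repeating the construction gives a global one.

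It remains to check (iii). Put $s_0(f)=f\ln f+(1-f)\ln(1-f)$. Up to a constant,
\[
E=\iint w\big(s_0(f)+\omega f\big)+\frac{\lambda^2}2\|\nabla\psi\|_2^2 .
\]
Replace $s_0$ by the smooth function $s_\theta(f)=s_0(\theta+(1-2\theta)f)$. By the chain rule along characteristics and by (ii), the modified entropy has derivative $\iint Q(f)(s_\theta'(f)+\omega)$. We symmetrise its negative as in \eqref{dsym}. Since $0\le s_\theta''\le s_0''$, the resulting integrand is bounded below uniformly in $\theta$. Fatou's lemma gives (iii) as $\theta\to0$.

\end{document}
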